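\documentclass[10pt, a4paper]{amsart}

\usepackage{mathrsfs, amsmath, amsthm, amssymb, enumerate}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tors}{\mathbf{Tors}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\chs}{ch}
\DeclareMathOperator{\lift}{lift}

\newcommand{\ca}[1]{\mathscr{#1}}
\newcommand{\kb}{\bar{k}}
\newcommand{\ee}{\mathbf{e}}

\theoremstyle{plain}
\newtheorem*{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
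\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\numberwithin{equation}{section}

\title{Existence of fiber functors over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Tannakian category over a local field of characteristic zero has a fiber functor over the ground field as soon as its simple objects have commutative endomorphism rings. Nothing is assumed about the band. For commutative bands this statement is a part of local Tate duality.

The essential case is that of a finite band over a $p$-adic field. Here we count the fiber functors. By moving branch points on the Fargues--Fontaine curve we write their number as a sum indexed by simple objects, and we then show that every term is positive. As applications we obtain existence results for embedding problems with arbitrary kernel and for rational points on homogeneous spaces with arbitrary stabilizers.
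\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{section:introduction}

Any two fiber functors of a Tannakian category $\ca{T}$ over a field $k$ are locally isomorphic. This was proved by Deligne \cite{DELIGNE}, and Sch\"appi \cite{SCHAEPPI} gave an elementary proof based on scalar extension. The fiber functors therefore form a gerbe. One is left with the question whether this gerbe has a point over $k$, that is, whether $\ca{T}$ is \emph{neutral}. Only then is $\ca{T}$ the category of representations of an affine group scheme.

The example which made non-neutral categories necessary is that of motives in characteristic $p$ (see \cite{MILNE_ORIGINS}). They have no fiber functor over $\mathbb{Q}_p$ or $\mathbb{R}$, because a supersingular elliptic curve has a quaternion algebra of endomorphisms which remains a division algebra over these fields. We show that over a local field, a failure of neutrality always comes with such a noncommutative division algebra.

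\begin{mainthm}
Let $\ca{T}$ be a Tannakian category over a local field $k$ of characteristic zero. If the endomorphism ring of every simple object of $\ca{T}$ is commutative, then $\ca{T}$ is neutral.
\end{mainthm}

If the band is a finite commutative group or a torus, this is Tate duality for $H^2$. See \cite[VI.3.5.3]{SAAVEDRA} and \cite[Proposition~12.1]{IAKOVENKO} for Tannakian formulations, and \cite{DS} for the earlier version in terms of embedding problems. For a connected algebraic band it follows from Borovoi's abelianization \cite{BOROVOI}. In that case the elementary obstruction, which is defined in terms of rational functions, already suffices over a $p$-adic field \cite{BCS}. It does not suffice for finite bands: Florence \cite{FLORENCE} found homogeneous spaces with finite stabilizers which have a zero-cycle of degree one and no rational point. In particular, one cannot produce a fiber functor by treating one prime at a time. Over number fields the theorem is false (Remark~\ref{rmk:sharp}).

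Our proof counts fiber functors. The model is the Frobenius--Mednykh formula, which writes the number of $G$-covers of a closed surface as a sum over the irreducible characters of $G$. In the language of Dijkgraaf and Witten \cite{DW}, a single term of this sum is obtained by allowing one branch point and weighting its monodromy by a central idempotent. The idea of treating a $p$-adic field as a surface in such a theory goes back to Kim \cite{KIM}. For $p$-groups, a formula of this kind was found by Yamagishi \cite{YAMAGISHI} and explained in these terms by Ben-Bassat and Gropper \cite{BG}. To deal with arbitrary finite groups we need a surface which can actually be punctured, and we use the Fargues--Fontaine curve \cite{FF}. It provides one term for each Galois invariant irreducible character. Separately, the solvability of local Galois groups gives an expression for the same number which is explicit, but has coefficients of both signs. A comparison of the two shows that no cancellation can occur.

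In \S\ref{section:background}, we recall what we need about gerbes and about the curve. In \S\ref{section:covers}, we study branched covers of the curve when branch points move and collide. In \S\ref{section:counting}, we use this to prove the theorem for finite bands, together with a lower bound for the number of fiber functors. In \S\ref{section:neutrality}, we pass to arbitrary bands and give applications.

\section{Background}\label{section:background}

\subsection{Gerbes and their Brauer classes}\label{section:gerbes}

Let $k$ be a local field of characteristic zero and let $\Gamma=\Gal(\kb/k)$. We write $\ee(x)=\exp(2\pi i x)$, and $\ee(\beta)=\ee(\inv\beta)$ for $\beta\in\Br(k)$. Tannakian categories are assumed to be essentially small. We use local duality and the local Euler characteristic formula \cite[I.2]{MILNE_ADT}, and the finiteness of $H^1(k,G)$ for linear algebraic groups $G$ \cite[III.4]{SERRE}.

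A finitely generated Tannakian category $\ca{T}$ has a fiber functor over $\kb$. Its semilinear automorphisms form an extension
\[
1\longrightarrow G\longrightarrow\Pi\longrightarrow\Gamma\longrightarrow 1,
\]
where $G$ is a linear algebraic group over $\kb$, which we call the band. The category $\ca{T}$ is that of continuous semilinear representations of $\Pi$ which are algebraic on $G$. The fiber functors over $k$ are the continuous sections of $\Pi\to\Gamma$, and isomorphisms between them are given by conjugation by $G$ (see \cite{DELIGNE} and \cite{LR}). We identify the gerbe of $\ca{T}$ with $\Pi$.

A \emph{twisted gerbe} $(\Pi,\alpha)$ consists of a gerbe with finite band and a locally constant $2$-cocycle $\alpha$ on $\Pi$ with values in $\kb^\times$. We write cocycles additively. An $\alpha$-representation is a semilinear projective representation with cocycle $\alpha$. The group $\Gamma$ acts on the set $\Irr_\alpha(G)$ of irreducible $\alpha$-representations of $G$ over $\kb$. If $\chi$ is fixed by $\Gamma$, Schur's lemma gives a unique class $\beta_\chi\in\Br(k)$ such that $\chi$ extends to an $(\alpha-\beta_\chi)$-representation of $\Pi$. For general $\chi$ we obtain a class $\beta_\chi$ over its field of definition. The simple $\alpha$-representations of $\Pi$ correspond to the $\Gamma$-orbits in $\Irr_\alpha(G)$, and up to sign $\beta_\chi$ is the class of the endomorphism ring.

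\begin{dfn}
A twisted gerbe is \emph{Brauer trivial} if $\beta_\chi=0$ for all $\chi\in\Irr_\alpha(G)$, that is, if its simple $\alpha$-representations have commutative endomorphism rings. The \emph{mass} of a twisted gerbe is the finite sum
\[
\mass(\Pi,\alpha)=\frac{1}{|G|}\sum_{\sigma}\ee(\sigma^{*}\alpha)
\]
over the continuous sections $\sigma\colon\Gamma\to\Pi$.
\end{dfn}

Thus $\mass(\Pi,0)$ is the sum of $1/|\Aut\omega|$ over the isomorphism classes of fiber functors $\omega$ over $k$. Brauer triviality is preserved by the base change $\Pi_{k'}$ to a finite extension $k'$ of $k$.

For a finite \'etale $k$-scheme $\Omega$, we write $\Pi^\Omega$ for the gerbe of maps from $\Omega$ to $\Pi$. It has band $G^{\Omega(\kb)}$, and the norm of $\alpha$ is a twist $\alpha^\Omega$ on it. An invariant $\chi\in\Irr_\alpha(G)$ has an external tensor power $\chi^\Omega$, which is again invariant. If $\Omega=\Spec k'$, then Shapiro's lemma gives
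\[
\mass(\Pi^\Omega,\alpha^\Omega)=\mass(\Pi_{k'},\alpha).
\]
In this case the invariant irreducible representations for $\Pi^\Omega$ correspond to those $\chi\in\Irr_\alpha(G)$ which are fixed by $\Gal(\kb/k')$. We use the notation $\chi^\Omega$ for these as well.

The class of $\alpha$ is torsion, so it comes from an extension $\tilde\Pi$ of $\Pi$ by some $\mu_n$. The class of $\alpha^\Omega$ then comes from $\tilde\Pi^\Omega$. We therefore regard the following as part of the data of a twisted gerbe: an extension $\tilde\Pi$ of $\Pi$ by a group $Z$ of the form $\mu_n^{\Omega_0}$, whose pushout along the norm $\lambda\colon Z\to\mu_n$ gives $\alpha$. The group $Z$ is central in the band $\tilde G$ of $\tilde\Pi$, and $\Irr_\alpha(G)$ is the set of irreducible representations of $\tilde G$ on which $Z$ acts by $\lambda$.

\subsection{The Fargues--Fontaine curve}\label{section:curve}

From now until the end of \S\ref{section:counting}, $k$ is a finite extension of $\mathbb{Q}_p$ with uniformizer $\varpi$ and residue field $\mathbb{F}_q$. The letter $F$ denotes a complete algebraically closed valued field containing $\bar{\mathbb{F}}_q$, with $|F^\times|=\mathbb{R}_{>0}$. Extensions of such fields are isometric.

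Let $b\in F$ with $0<|b|<1$. For $0<\rho<1$, the formula $|\sum[a_n]\varpi^n|_\rho=\sup|a_n|\rho^n$ defines a multiplicative norm on $W_{O_k}(O_F)[1/\varpi,1/[b]]$. For $I=[\rho_1,\rho_2]$ with $\rho_1<\rho_2$, let $B_I$ be the completion for $\max(|\cdot|_{\rho_1},|\cdot|_{\rho_2})$. The annuli $Y_I$ with coordinate rings $B_I$ glue to an adic space $Y$. The Fargues--Fontaine curve is the quotient $X=Y/\varphi^{\mathbb{Z}}$ by Frobenius. It has the same vector bundles as the schematic curve. We use the following facts.
\begin{enumerate}
\item[(X1)] The ring of a connected affinoid open subset of $Y$ is a principal ideal domain. Its maximal ideals are the \emph{classical points}, the zeros of the elements $\varpi-[a]$. The residue field of a classical point is a complete algebraically closed extension of $k$, and each of its elements is the value of some $[c]$. A classical point remains a single classical point after extension of $F$.
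\item[(X2)] Finite \'etale covers of $X$ are equivalent to finite \'etale $k$-schemes. For a finite extension $K$ of $k$, the cover $X_K=X\otimes_kK$ is the curve attached to $K$.
\item[(X3)] The map $a\mapsto s_a=\sum_{n\in\mathbb{Z}}\varpi^n[a^{q^{-n}}]$ is a bijection from the maximal ideal of $O_F$ to $H^0(X,O(1))$. A non-zero section has exactly one zero, which is simple. This gives a bijection between non-zero sections modulo $k^\times$ and classical points of $X$.
\item[(X4)] The pullback to $X$ of the $\mu_n$-gerbe over $k$ with invariant $j/n$ is the gerbe of $n$-th roots of $O(\pm j)$. The sign depends only on conventions.
\end{enumerate}
For (X1)--(X3), see \cite[Chapters 2, 6 and 8]{FF} and \cite[\S\S II.1--II.2]{FS}. Fact (X4) is the identification of the fundamental class of the curve with that of class field theory, see \cite[\S\S2--3]{FARGUES}. From now on, ``point'' means classical point.

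We also need discs. Let $\xi=\varpi-[a]$, let $C$ be the residue field at its zero, and let $\eta\in F$ with $0<|\eta|<|a|$. The ring of the disc $|\xi|\leq|[\eta]|$ is $S[1/[\eta]]$, where $S$ is the $[\eta]$-adic completion of $W_{O_k}(O_F)[T]/(\xi-[\eta]T)$. Since $\xi,[\eta]$ is a regular sequence, $S$ has no $[\eta]$-torsion, and
\begin{equation}\label{eqn:disc}
S/[\eta]=(O_C/[\eta])[T].
\end{equation}
Hence the ring of the disc has a multiplicative norm with unit ball $S$, whose reduction is a polynomial ring in $T$ over a field. An element of norm one is a unit if its reduction is constant, and it is prime if its reduction has degree one.

By a \emph{chart} we mean the ring of such a disc or a ring $B_I$. Its norm is the maximum of one, respectively two, multiplicative \emph{boundary norms} $|\cdot|_j$.

\subsection{Branched torsors}\label{section:torsors}

Let $E$ be a finite group and let $N$ be a multiple of $|E|$. For a $k$-algebra $A$ and $f\in A$, put $A[u]=A[U]/(U^N-f)$. Let $\Tors(A,f)$ be the groupoid of $\mu_N$-equivariant $E$-torsors over $A[u]$. These are the torsors on the $N$-th root stack, so $f$ only matters up to a unit. If $(A,J)$ is a henselian pair, then $\Tors(A,f)\to\Tors(A/J,f)$ is an equivalence, since finite $A$-algebras are again henselian along $J$.

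If $R$ is a chart and $f$ is squarefree, Abhyankar's lemma identifies $\Tors(R,f)$ with the groupoid of $E$-torsors over $\Spec R[1/f]$. Its objects are vector bundles with extra structure, so they glue. For a finite set $D$ of points of $X$ we obtain a groupoid $\Tors(X-D)$. Restriction to $u=0$ associates to an object its \emph{monodromy} at $x\in D$, a homomorphism $\mu_N\to E$ over the residue field of $x$, up to conjugation. The torsor extends over $x$ if and only if its monodromy is trivial.

\section{Branched covers of the Fargues--Fontaine curve}\label{section:covers}

The aim of this section is to show that branched covers of $X$ behave like those of a compact Riemann surface. They are finite in number, they persist when the branch points move, and a sphere splits off when two branch points collide. We use an analogue of Montel's theorem, which we phrase in terms of ultraproducts. This requires equations for covers with uniformly bounded coefficients.

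\subsection{Bounded bases}\label{section:bases}

Let $R$ be a chart, and let $K_j$ be the completion of its fraction field for $|\cdot|_j$.

\begin{lemma}\label{lemma:orthogonal}
Let $M$ be a finite free $R$-module. For each $j$, let $\|\cdot\|_j$ be a norm on $M\otimes K_j$ which has an orthonormal basis. Then $M$ has an $R$-basis which is orthogonal for every $\|\cdot\|_j$.
\end{lemma}

\begin{proof}
By weak approximation there is such a basis over the fraction field. Clearing denominators, we find one for a submodule $M_0\subseteq M$ of finite colength. By induction it suffices to treat $M=M_0+Rv/d$, where $d$ is prime and $v\in M_0$ is not in $dM_0$. By (X1) we can assume that the coordinates of $v$ are Teichm\"uller elements. After rescaling, we have $v\equiv e_1+\dots+e_r$ modulo $d$ for a basis $e_1,\dots,e_n$ of $M_0$ which is orthogonal for all the norms. Choose this basis with $r$ minimal. If $r=1$, we replace $e_1$ by $e_1/d$ and are done.

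If $R=B_I$, take $d=z-1$ with $z=\varpi/[a]$. This $z$ is a unit with $|z|_1\leq1\leq|z|_2$. If $R$ is a disc, put $z=1$. Suppose that there are $h\neq i$ in $\{1,\dots,r\}$ and $m\in\mathbb{Z}$ with $\|z^me_h\|_j\leq\|e_i\|_j$ for all $j$. Replacing $e_i$ by $e_i+z^me_h$ then preserves orthogonality and decreases $r$, which is impossible.

So if $r\geq2$, then $R=B_I$ and $|z|_1<1<|z|_2$. Moreover, of any two of the vectors $z^me_i$ with $m\in\mathbb{Z}$ and $i\leq r$, one is strictly larger for $\|\cdot\|_1$ and strictly smaller for $\|\cdot\|_2$. Enumerate these vectors as $(u_m)_{m\in\mathbb{Z}}$, with $\|u_m\|_1$ decreasing and $\|u_m\|_2$ increasing. Then $u_{m+r}=zu_m$. The vector $v_m=u_m+\dots+u_{m+r-1}$ is congruent to $v$ modulo $d$. Its strictly dominant term is $u_m$ for the first norm and $u_{m+r-1}$ for the second. Therefore the elements
\[
v_1/d,\dots,v_r/d,e_{r+1},\dots,e_n
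\]
of $M$ are orthogonal for both norms. They generate $M$, because $v_{m+1}-v_m=du_m$ and $v_{r+1}=zv_1$.
\end{proof}

\begin{lemma}\label{lemma:different}
For every $n$ there is a positive integer $c_n$ with the following property. Let $K$ be a complete nonarchimedean field of characteristic zero with $|K^\times|=\mathbb{R}_{>0}$. Then every \'etale $K$-algebra of dimension $n$ has a basis of elements of spectral norm at most one whose discriminant has absolute value at least $|c_n|$.
\end{lemma}

\begin{proof}
It suffices to treat fields. Call an \'etale algebra $c$-good if there are finitely many elements $a_i,b_i$ of norm at most one with $cx=\sum a_i\Tr(b_ix)$ for all $x$. By the Cauchy--Binet formula, some $n$ of the indices then satisfy $|\det\Tr(a_ib_h)|\geq|c|^n$. The corresponding $a_i$ have discriminant of absolute value at least $|c|^{2n}$. So we need to show that every extension of degree $n$ is $c$-good for a bounded positive integer $c$.

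Unramified extensions are $1$-good. If $|v|=1$, the elements $T^i,T^{-i}$ show that $K[T]/(T^m-v)$ and its factors are $m$-good. The constants multiply in towers. A subfield of index $m$ in a $c$-good extension is $mc$-good, as one sees by taking traces of the $a_i$ and $b_i$. Finally, inertia groups are solvable. Any extension of degree $n$ therefore lies in a tower of bounded degree consisting of an unramified step, the adjunction of roots of unity, and Kummer steps. The radicands can be scaled to have absolute value one.
\end{proof}

For a finite $R$-algebra $\ca{A}$, the spectral norm is the maximum of the spectral norms of the algebras $\ca{A}\otimes K_j$.

\begin{prop}\label{prop:bounded_basis}
Let $\ca{A}$ be a generically \'etale $R$-algebra which is free of rank $n$. Put $\theta=\rho_1/\rho_2$ if $R=B_{[\rho_1,\rho_2]}$, and $\theta=1$ if $R$ is a disc. Then $\ca{A}$ has an $R$-basis of elements of spectral norm at most one whose discriminant $\Delta$ satisfies $\theta^{2n}|c_n|_j\leq|\Delta|_j\leq1$ for all $j$.
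\end{prop}

\begin{proof}
Apply Lemma~\ref{lemma:orthogonal} to the norms for which the bases of Lemma~\ref{lemma:different} are orthonormal. After multiplication by units $[c]\varpi^m$, all norms of the resulting basis vectors lie in $[\theta,1]$. The claim follows, since the determinant of an orthogonal basis has absolute value equal to the product of the norms.
\end{proof}

By Cramer's rule for the trace form, the coordinates of an element in such a basis are bounded by a constant times its spectral norm. The constant depends only on $n$, $\theta$ and the numbers $|p|_j$.

\subsection{Moving the branch points}\label{section:moving}

Fix an ultrafilter $\ca{U}$ on a set of indices $i$. ``Most $i$'' refers to $\ca{U}$, and $\prod_{\ca{U}}$ denotes the ultraproduct of rings or groupoids. For Banach rings $R_i$, let $A\subseteq\prod_{\ca{U}}R_i$ be the ring of bounded families and let $J\subseteq A$ be the ideal of families whose norms tend to zero. The pair $(A,J)$ is henselian, by Newton's method in the $R_i$. The quotient $R_{\ca{U}}=A/J$ is the \emph{metric ultraproduct}. We consider two situations.
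\begin{enumerate}
\item[(a)] We are given extensions $F_i$ of $F$ with metric ultraproduct $\hat F$. The rings $R_i$ and $\hat R$ are the rings $B_I$ formed with $F_i$ and $\hat F$.
\item[(b)] We are given $\xi=\varpi-[a]$ over $F$ and non-zero $\eta_i\in F$ tending to zero. Put $T=\xi/[\eta_i]$, and let $\hat C$ be the metric ultrapower of the residue field at $\xi=0$. For a fixed $r>0$, $R_i$ is the ring of the disc $|T|\leq r$ in $Y$, and $\hat R$ is the ring of the ordinary disc $|T|\leq r$ over $\hat C$.
\end{enumerate}
A prime denotes the same objects for an interval in the interior of $I$, respectively for a smaller radius.

\begin{lemma}\label{lemma:montel}
There is a natural homomorphism $\hat R\to R_{\ca{U}}$ which is isometric for each boundary norm. The restriction $R_{\ca{U}}\to R'_{\ca{U}}$ factors through $\hat R'$.
\end{lemma}

\begin{proof}
In (a), the ring $W_{O_k}(\prod O_{F_i})[1/\varpi,1/[b]]$ maps to $R_{\ca{U}}$, and to $\hat R$ with dense image. The two maps induce the same seminorms, which gives the homomorphism. If $\sum[a_n]\varpi^n$ has norm at most one in $R_i$, then its terms with $|n|>n_0$ have norm at most $\epsilon^{n_0}$ in $R_i'$ for a fixed $\epsilon<1$. The remaining $a_n$ are bounded independently of $i$. So the image of $R_{\ca{U}}$ lies in the closure of $\hat R'$, which is closed.

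In (b), formula \eqref{eqn:disc} identifies $R_{\ca{U}}$ with the metric ultrapower of the ring of the ordinary disc of radius $r$ over $C$. The same argument applies to power series in $T$.
\end{proof}

Let $f_i\in R_i$ be a bounded family of squarefree elements whose class in $R_{\ca{U}}$ is a squarefree element $\hat f\in\hat R$. Write $f=(f_i)\in A$. We obtain a functor
\[
\lift\colon\Tors(\hat R,\hat f)\longrightarrow\Tors(R_{\ca{U}},f)\simeq\Tors(A,f)\longrightarrow\prod\nolimits_{\ca{U}}\Tors(R_i,f_i).
\]
It is compatible with restriction, Frobenius, extension of the fields, and homomorphisms of finite groups. It is faithful, because the two ring homomorphisms which are used are injective.

\begin{prop}\label{prop:local_comparison}
\begin{enumerate}
\item[(i)] Any isomorphism $\lift(P)\to\lift(P')$ comes, after restriction to the $R_i'$, from an isomorphism over $\hat R'$.
\item[(ii)] Any family of objects of $\Tors(R_i,f_i)$ is, after restriction to the $R_i'$, isomorphic to the lift of an object of $\Tors(\hat R',\hat f)$.
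\end{enumerate}
\end{prop}

\begin{proof}
The boundary norms of the $f_i$ are bounded away from zero for most $i$. By decomposing under $\mu_N$, we see that $A[u]$ consists of the families in $\prod_{\ca{U}}R_i[u]$ of bounded spectral norm. In particular it is integrally closed in this ring. An isomorphism as in (i) is a point of a finite $A[u]$-scheme, so it is defined over $A[u]$. Now (i) follows from Lemma~\ref{lemma:montel}.

For (ii), let $\ca{A}_i$ be the coordinate ring of the $i$-th torsor over $R_i[u]$, and put $e=|E|$. This ring is free of rank $Ne$ over $R_i$, with discriminant ideal $(f_i^{(N-1)e})$. In the bases of Proposition~\ref{prop:bounded_basis}, the multiplication, the elements $1$ and $u$, the action of $E$ and the $\mu_N$-grading all have bounded coordinates. They define a free $A$-algebra $\ca{A}$ with an action of $E\times\mu_N$, and $\ca{A}^E=A[u]$. The bounds on the discriminants show that the discriminant of $\ca{A}$ is $f^{(N-1)e}$ times a unit of $A$.

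Let $\hat{\ca{A}}=\ca{A}\otimes_A\hat R'$. Its ring of $E$-invariants is $\hat R'[u]$, since we are in characteristic zero. We claim that $E$ acts freely on its spectrum. The residue fields of $\hat R'$ at maximal ideals are algebraically closed, and the number of points of a fiber of $\hat{\ca{A}}$ is the rank of the trace form. Where $\hat f\neq0$, the fiber has $Ne$ points and $N$ orbits. At a zero of $\hat f$, the corank of the trace form is at most the order $(N-1)e$ of the discriminant. This fiber has at least $e$ points and only one orbit. The claim follows.

Freeness means that for $g\neq1$ the elements $x-gx$ generate the unit ideal. It passes from $\hat{\ca{A}}$ to $\ca{A}\otimes R'_{\ca{U}}$, and then to $\ca{A}\otimes A'$, because $J'$ lies in the Jacobson radical. So $\hat{\ca{A}}$ and $\ca{A}\otimes A'$ are torsors, and the second exhibits the given family as the lift of the first.
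\end{proof}

\begin{rmk}\label{rmk:monodromy}
The functor $\lift$ preserves monodromy. Indeed, choose a zero of each $f_i$. Evaluation at these zeros maps $A/f$ to the ring $V$ of bounded families in the residue fields. This is a strictly henselian valuation ring. An object of $\Tors(A,f)$ restricts to a $\mu_N$-equivariant torsor over $V$. Its generic fiber gives the monodromy at the chosen zeros for most $i$, and its special fiber gives the monodromy at the limiting zero of $\hat f$.
\end{rmk}

In situation (a), let $D_i$ and $\hat D$ be finite sets of points on the curves $X_i$ and $\hat X$ formed with $F_i$ and $\hat F$. We say that $D_i$ \emph{converges} to $\hat D$ if on each annulus their preimages have equations $f_i$ and $\hat f$ as above.

\begin{thm}\label{thm:moving}
If $D_i$ converges to $\hat D$, then $\lift$ induces an equivalence
\[
\Tors(\hat X-\hat D)\simeq\prod\nolimits_{\ca{U}}\Tors(X_i-D_i).
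\]
\end{thm}

\begin{proof}
If $\rho_2^{q^2}<\rho_1<\rho_2^q$, then the curve is obtained from $Y_{[\rho_1,\rho_2]}$ by identifying the disjoint annuli $Y_{[\rho_1,\rho_2^q]}$ and $Y_{[\rho_1^{1/q},\rho_2]}$ through $\varphi$. A torsor is thus a torsor on one annulus together with an isomorphism on another. This description remains valid when the interval is shrunk slightly. Part (ii) of Proposition~\ref{prop:local_comparison} produces the torsor. Part (i) produces the gluing isomorphism and all morphisms. The required compatibilities follow from faithfulness.
\end{proof}

\begin{cor}\label{cor:finite}
The groupoid $\Tors(X-D)$ is equivalent to a finite one. Base change along any extension $F\subseteq F'$ is an equivalence.
\end{cor}

\begin{proof}
Algebraically closed non-trivially valued fields are model complete \cite{ROBINSON}, so $F'$ embeds over $F$ in an ultrapower of $F$. Since $|F'|=|F|$, it also embeds in the metric ultrapower $\hat F$. By Theorem~\ref{thm:moving}, base change from $F$ to $\hat F$ is the diagonal functor from $\Tors(X-D)$ to its ultrapower. This is fully faithful, as automorphism groups are finite. All base change functors are faithful, so it follows that they are all fully faithful. If the groupoid is finite, then the diagonal is an equivalence, and hence so is base change to $F'$.

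Let $P$ be a torsor over $F'$. We claim that its base changes along any two $F$-embeddings $F'\to F''$ are isomorphic. Such a pair of embeddings defines a point of the Berkovich spectrum $\ca{M}$ of $F'\hat\otimes_FF'$. By full faithfulness, the truth of the claim only depends on this point. For $x\in\ca{M}$, let $F_x$ be a completed algebraic closure of the residue field. If an ultrafilter on $\ca{M}$ converges to $x$, then $F_x$ embeds in the metric ultraproduct of the fields $F_y$, compatibly with both embeddings of $F'$. Theorem~\ref{thm:moving} thus shows that the claim holds on an open and closed subset of $\ca{M}$. This subset contains the diagonal point. The norm on $F'\hat\otimes_FF'$ is multiplicative, since $F$ is algebraically closed \cite{BEN_YAACOV}. So this ring has no non-trivial idempotents, and $\ca{M}$ is connected \cite[\S7.4]{BERKOVICH}. This proves the claim.

Suppose that $P_1,P_2,\dots$ are pairwise non-isomorphic. Let $F'$ be the metric ultrapower of $F$ for a non-principal ultrafilter on $\mathbb{N}$, and let $P$ correspond to the family $(P_i)$. There are two embeddings of $F'$ in its own metric ultrapower: the diagonal, and the ultrapower of $F\to F'$. The two base changes of $P$ correspond to the constant family $(P)$ and to the family $(P_{i,F'})$. By the claim, $P_{i,F'}\cong P$ for most $i$. This contradicts full faithfulness.
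\end{proof}

\subsection{Collision of branch points}\label{section:collision}

Consider situation (b), with a non-principal ultrafilter on $\mathbb{N}$. Let $x_0\in X$ be the image of the zero of $\xi$, and let $x_i$ be the point $T=1$ in the $i$-th disc.

The local ring of $X$ at $x_0$ is strictly henselian, so small discs around $x_0$ contain the $N$-th roots of unity. A \emph{Kummer torsor} on a small punctured disc or annulus centered at $x_0$ is one induced from the cover $u^N=\xi$ along a homomorphism $\mu_N\to E$. This cover is connected, since its reduction over any circle is irreducible. So Kummer torsors always form the same groupoid $\ca{K}$, that of homomorphisms $\mu_N\to E$ and conjugations. Any torsor branched at $x_0$ is Kummer on a sufficiently small punctured disc, again because the local ring is strictly henselian. The same remarks apply to the cover $u^N=T$ near infinity in $\mathbb{A}^1_{\hat C}$.

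\begin{prop}\label{prop:collision}
Let $D$ be a finite set of points containing $x_0$. Gluing defines an equivalence
\[
\Tors(X-D)\times_{\ca{K}}\Tors(\mathbb{A}^1_{\hat C}-\{0,1\})\simeq\prod\nolimits_{\ca{U}}\Tors(X-D-x_i)
\]
which is natural in $E$. The fiber product is formed using the germs at $x_0$ and at infinity. The monodromy at $0$ and $1$ becomes the monodromy at $x_0$ and $x_i$.
\end{prop}

\begin{proof}
There are finitely many torsors $P'$ on $\mathbb{A}^1_{\hat C}-\{0,1\}$. Choose $r>1$ such that all of them are Kummer on $|T|\geq r$. The lift of $P'$ to the discs $|T|\leq2r$ in $X$ is then Kummer on the annuli $r\leq|T|\leq2r$. Indeed, the ring of this annulus over $\hat C$ maps to the metric ultraproduct of the rings of the annuli in $X$, and isomorphisms of torsors lift along a henselian ideal. By Corollary~\ref{cor:finite}, for large $i$ all objects $P$ of $\Tors(X-D)$ are Kummer on $0<|T|\leq2r$. Given an isomorphism of germs, we can therefore glue the lift of $P'$ to the restriction of $P$ to the complement of $|T|<r$. This defines a faithful functor.

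Let $(P_i)$ be an object of the right hand side. Apply Proposition~\ref{prop:local_comparison} with $f_i=T(T-1)$ to discs of increasing radius. This yields a finite \'etale analytic torsor $P'$ on $\mathbb{A}^1_{\hat C}-\{0,1\}$ whose lift is isomorphic to $(P_i)$ on each disc. By L\"utkebohmert's theorem \cite{LUETKEBOHMERT}, finite \'etale analytic covers of an algebraic curve in characteristic zero, and their morphisms, are algebraic. So $P'$ is algebraic, and $P_i$ is Kummer on $r\leq|T|\leq2r$ for most $i$. If we extend this Kummer torsor inwards, we obtain an object of $\Tors(X-D)$. By finiteness, this object and the gluing isomorphism are the same for most $i$. Thus the functor is essentially surjective.

Finally, consider an isomorphism between two glued families. Its restriction to the outer part extends uniquely over the punctured disc, since the torsors are Kummer there. The result is the same for most $i$. By Proposition~\ref{prop:local_comparison}(i), its restriction to the inner part comes from an isomorphism over $\hat C$ on $|T|\leq3r/2$. This extends uniquely to infinity, for the same reason as before. The two isomorphisms agree in $\ca{K}$, so the functor is full.
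\end{proof}

\section{Counting fiber functors}\label{section:counting}

\subsection{The decomposition of the mass}\label{section:decomposition}

In this section we prove the following theorem. It makes no assumption on the Brauer classes.

\begin{thm}\label{thm:decomposition}
One can associate a complex number $z(\chi)$ to every twisted gerbe $(\Pi,\alpha)$ over $k$ and every $\chi\in\Irr_\alpha(G)^\Gamma$ in such a way that the following hold:
\begin{enumerate}
\item[(i)] $\mass(\Pi,\alpha)=\sum_{\chi\in\Irr_\alpha(G)^\Gamma}z(\chi)$;
\item[(ii)] $z(\chi^\Omega)=z(\chi)^{\deg\Omega}$ for every finite \'etale $k$-scheme $\Omega$.
\end{enumerate}
\end{thm}

We fix $F$ and begin with an untwisted gerbe $\Pi$ with finite band $G$. It is pulled back from an extension $1\to G\to E\to\Gal(L/k)\to1$, where $L$ is a finite Galois extension of $k$ containing the $|G|$-th roots of unity. A \emph{section} of $\Pi$ over $X-D$ is an object $P$ of $\Tors(X-D)$ together with an isomorphism between $P/G$ and the torsor $X_L$. By (X2), sections over $X$ are the same as fiber functors over $k$. We write $\int_P$ for the sum over the isomorphism classes of a finite groupoid, with weights $1/|\Aut P|$.

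Let $x\in D$ have residue field $C$, and let $\chi$ be a simple representation of the gerbe over $C$. The monodromy of a section $P$ at $x$ makes $\chi$ a representation of $\mu_N$. Let $m_j$ be the multiplicity of the $j$-th power of the standard character in it, and put
\[
w_\chi(P,x)=\frac{\chi(1)}{|G|}\sum_{j\in\mathbb{Z}/N}m_j\,\ee(-j/N).
\]
This involves no choices. If we trivialize the gerbe over $C$ and identify $\mu_N(C)$ with $\mu_N(\mathbb{C})$, then the monodromy becomes a conjugacy class $g$ in $G$, and the weight is $w_\chi(g)=\chi(1)\chi(g^{-1})/|G|$. These functions are the primitive central idempotents of $\mathbb{C}[G]$. A point $y$ of $X_L$ above $x$ identifies the simple representations over $C$ with $\Irr(G)$, and we then write $w_\chi(P,y)$ for $\chi\in\Irr(G)$. For invariant $\chi$, the choice of $y$ is irrelevant.

Define $\Theta(x,\chi)=\int_Pw_\chi(P,x)$, where $P$ runs over the sections on $X-x$. The sum of the $w_\chi$ is the characteristic function of the identity, so
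\begin{equation}\label{eqn:sum}
\mass(\Pi,0)=\sum\nolimits_\chi\Theta(x,\chi).
\end{equation}

We study these numbers by means of two sums which depend on a moving point. Let $K$ be a finite extension of $k$. Let $t$ be a non-zero section of $O(1)$ on $X_K$, with zero $y_0$ above $x_0\in X$, and let $D$ be a finite set of points containing $x_0$. We call a non-zero section $s$ of the same bundle, over some extension of $F$, \emph{admissible} if its zero $y_s$ lies above a point $x_s\notin D$.

For the first sum, take $K=L$ and $D=\{x_0\}$, and fix $\chi_0,\chi_1\in\Irr(G)$. Put
\[
\Sigma_1(s)=\int_Pw_{\chi_0}(P,y_0)\,w_{\chi_1}(P,y_s),
\]
where $P$ runs over the sections on $X-D-x_s$.

For the second sum, fix $\chi\in\Irr(G)^\Gamma$ and take $D=\{x_0,x_\infty\}$ with $x_\infty\neq x_0$. Fix also a field $k\subseteq k'\subseteq K$, a finite Galois module $M$ over $k'$, a homomorphism $\Res_{K/k'}\mu_m\to M$, and an $M$-torsor $\Omega$ over $k'$. We regard $\Omega$ as a $k$-scheme, of degree $n$ say. Twisting it by the Kummer class of $c\in K^\times$ gives another torsor $\Omega_c$. Twisting it by the Kummer class of $s/t$ gives a cover $\Omega_s$ of $X$ of degree $n$, branched at most at $x_0$ and $x_s$. Put
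\[
\Sigma_2(s)=\int_P\prod_{y\mapsto x_\infty}w_\chi(P,y).
\]
Here $P$ runs over the sections of $\Pi$ on $\Omega_s$ which are branched only at the points $y$ above $x_\infty$.

The second sum is also a count of torsors on $X-D-x_s$. Let $E_n$ be the semidirect product of the symmetric group $S_n$ with the $n$-th fiber power of $E$ over $\Gal(L/k)$. The covers $X_L$ and $\Omega_s$ define a torsor under $\Gal(L/k)\times S_n$. We are counting its lifts to $E_n$ whose monodromy at $x_0$ and $x_s$ is conjugate into $S_n$. We take $N$ divisible by $m|E_n|$.

\begin{lemma}\label{lemma:constant}
The numbers $\Sigma_1(s)$ and $\Sigma_2(s)$ are the same for all admissible $s$ over $F$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:finite}, both sums are unchanged by extension of the field. Use (X3) for $K$, and let $s_{a'}$ and $s_{a''}$ be admissible over $F$. The Gauss seminorms on $F[T]$ with center $a'$ or $a''$ and radius at most $|a'-a''|$ form a segment joining $a'$ to $a''$. For $\tau$ in this segment, let $F_\tau$ be a completed algebraic closure of the residue field, let $a_\tau\in F_\tau$ be the image of $T$, and put $s_\tau=s_{a_\tau}$.

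If $\tau$ is an interior point, then $a_\tau\notin F$, and $s_\tau$ is admissible. Otherwise its zero would be defined over $F$. By (X3), $s_\tau$ would be a $K^\times$-multiple of a section over $F$, which forces $a_\tau\in F$.

It suffices to show that the sums are locally constant in $\tau$. Let $\tau_i\to\tau$, and choose a non-principal ultrafilter on $\mathbb{N}$. The field $F_\tau$ embeds in the metric ultraproduct of the $F_{\tau_i}$, with $a_\tau$ mapping to $(a_{\tau_i})$. The series in (X3) converge uniformly in $i$. So on each annulus the $s_{\tau_i}$ form a bounded family $s$, whose class is $s_\tau$. Taking norms to $X$, we see that $D\cup\{x_{s_{\tau_i}}\}$ converges to $D\cup\{x_{s_\tau}\}$.

Over $A\otimes_kK$, the equation of this divisor is the product of $s$, $t$ and a cofactor. These three are pairwise comaximal, since this is so in the limit. Hence $s/t$ is locally a unit times an $N$-th power on the root stack, and its Kummer torsor is defined over $A$. The functor $\lift$ thus sends $\Omega_{s_\tau}$ to the family $(\Omega_{s_{\tau_i}})$, and it clearly preserves $X_L$. It preserves the weights and the conditions on the monodromy by Remark~\ref{rmk:monodromy}. Theorem~\ref{thm:moving}, applied to the group and to its quotient, shows that the sums at $\tau$ and at $\tau_i$ agree for most $i$. Since the sequence was arbitrary, they are locally constant.
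\end{proof}

We evaluate the sums by letting $x_s$ approach $x_0$. Let $t_1$ be a non-zero section whose zero $y_1$ lies above $x_0$. Let $t'$ be a section which does not vanish at $y_1$, and put $s_i=t_1+\varpi^it'$. No two of the $s_i$ are proportional, so almost all of them are admissible.

\begin{lemma}\label{lemma:degeneration}
The points $y_{s_i}$ tend to $y_1$, and for large $i$ the points $x_{s_i}$ are the points $x_i$ of \S\ref{section:collision} for suitable $\eta_i$. On a fixed small disc around $y_1$ we have $s_i/t_1=(1-1/T)h_i$, where $h_i\to1$ uniformly. Outside any neighborhood of $y_1$, we have $s_i/t_1\to1$ uniformly.
\end{lemma}

\begin{proof}
The last claim is clear. A small disc around $y_1$ maps isomorphically to a disc around $x_0$. On it we have $s_i/t_1=(\xi+\varpi^iv)/\xi$ for a unit $v$. For large $i$, the numerator has the same reduction as $\xi$ after scaling, so it is prime. Let $x_i$ be its zero, and use (X1) to choose $\eta_i$ such that $[\eta_i]$ and $\xi$ have the same value at $x_i$. Then $\eta_i\neq0$ and $\eta_i\to0$. The element $\xi-[\eta_i]$ is prime with the same zero, so $\xi+\varpi^iv=(\xi-[\eta_i])h_i$. Finally, $|h_i-1|=|\varpi^iv+[\eta_i]|/|\xi|$ tends to zero.
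\end{proof}

\begin{prop}\label{prop:two_points}
The number $\Theta(x,\chi)$ is zero unless $\chi$ is invariant. For invariant $\chi$ it is a number $\Theta(\chi)$ independent of $x$. For distinct points $x,x'$, the sum $\int_Pw_\chi(P,x)w_{\chi'}(P,x')$ over the sections on $X-\{x,x'\}$ equals $\Theta(\chi)$ if $\chi$ is invariant and $\chi'=\chi$, and is zero otherwise.
\end{prop}

\begin{proof}
By (X3), every such sum is of the form $\Sigma_1(s)$. Let $\gamma\in\Gal(L/k)$. Choose $t_1$ such that $\chi_1$, read at its zero $y_1$, is the same as $\gamma\chi_1$ read at $y_0$. We compute $\Sigma_1(s_i)$ by Proposition~\ref{prop:collision}. The cover $X_L$ is trivial near $x_0$, so we need to count $G$-torsors on $\mathbb{A}^1-\{0,1\}$. By the classical Riemann existence theorem, those whose germ at infinity is identified with the Kummer torsor of $g\in G$ correspond to the factorizations $g=g_0g_1$. Their total weight is the convolution $(w_{\chi_0}*w_{\gamma\chi_1})(g)$. The $w_\chi$ are orthogonal idempotents, so Lemma~\ref{lemma:constant} gives
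\[
\Sigma_1(s)=\begin{cases}\Theta(x_0,\chi_0)&\text{if }\chi_0=\gamma\chi_1,\\0&\text{otherwise.}\end{cases}
\]
The left hand side does not depend on $\gamma$. Taking $\chi_1=\chi_0$, we see that $\Theta(x_0,\chi_0)=0$ unless $\chi_0$ is invariant. The formula for the sum follows, and independence of the point follows from its symmetry in $x$ and $x'$.
\end{proof}

\begin{prop}\label{prop:powers}
For invariant $\chi$ and every finite \'etale $k$-scheme $\Omega$, we have $\Theta(\chi^\Omega)=\Theta(\chi)^{\deg\Omega}$.
\end{prop}

\begin{proof}
We first show that $\Theta(\chi^{\Omega_c})$ is independent of $c\in K^\times$ in the situation of the second sum. Take $t_1=ct$ in Lemma~\ref{lemma:degeneration}. Functions close to $1$ have canonical $m$-th roots. Under Proposition~\ref{prop:collision}, with $r$ large, the cover $\Omega_{s_i}$ is therefore glued from the constant cover $\Omega_c$ of $X$ and a cover of the line built from the $m$-th root of $1-1/T$. The latter does not depend on $c$. It is unramified at infinity, and the compactifications of its components are projective lines.

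Consider a component of degree $\nu$. The $G$-torsors on it which are branched only at its $\nu$ points at infinity, with germs identified with those of $g_1,\dots,g_\nu$, are counted by the formula of Frobenius:
\[
\frac{1}{|G|}\#\Bigl\{h\in G^\nu:\prod_jh_jg_j^{-1}h_j^{-1}=1\Bigr\}=\sum_{\psi\in\Irr(G)}\Bigl(\frac{|G|}{\psi(1)}\Bigr)^{2\nu-2}\prod_jw_\psi(g_j).
\]
So for most $i$, $\Sigma_2(s_i)$ is a sum over the sections of $\Pi^{\Omega_c}$ on $X-\{x_0,x_\infty\}$. The weight at $x_\infty$ is that of $\chi^{\Omega_c}$, and the weight at $x_0$ is the product of the above expressions over the components. Proposition~\ref{prop:two_points} for $\Pi^{\Omega_c}$ gives
\[
\Sigma_2(s_i)=\Theta(\chi^{\Omega_c})\prod_{\text{components}}\bigl(|G|/\chi(1)\bigr)^{2\nu-2}.
\]
Independence of $c$ now follows from Lemma~\ref{lemma:constant}.

We prove the proposition by induction on $\deg\Omega$. Both sides are multiplicative in disjoint unions. So let $\Omega=\Spec k''$ with $k''\neq k$, and let $k'$ be a maximal proper subfield of $k''$ containing $k$. Local Galois groups are solvable, and solvable primitive permutation groups are of affine type. Hence $\Omega$ is a torsor over $k'$ under an irreducible Galois module $M$, which is killed by a prime $m$.

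Let $K$ be the splitting field of the Cartier dual $M^D$. The group $\Gal(K/k')$ is either trivial, or it has a normal subgroup of order prime to $m$ without non-zero fixed vectors in $M^D$. So $H^1(\Gal(K/k'),M^D)=0$, and $H^1(k',M^D)\to H^1(K,M^D)$ is injective. By Tate duality, the corestriction $H^1(K,M)\to H^1(k',M)$ is surjective. Over $K$, the module $M$ is a sum of copies of $\mu_m$. Thus $\Omega$ is obtained from the trivial torsor $M$ by finitely many twists of the kind considered above, and $\Theta(\chi^\Omega)=\Theta(\chi^M)$. The scheme $M$ is disconnected, so the induction hypothesis applies to its components.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomposition}]
We apply the above to the extension $\tilde\Pi$ of $\Pi$ by $Z$. The sum of the idempotents $w_\chi$ over the $\chi\in\Irr(\tilde G)$ lying above $\lambda$ is the idempotent $w_\lambda$ of $Z$, extended by zero. So the sum of the corresponding $\Theta(x,\chi)$ only involves sections of $\tilde\Pi$ on $X-x$ whose image in $\Pi$ extends over $x$. By (X2), such a section consists of a section $\sigma$ of $\Pi$ over $k$ and a trivialization over $X-x$ of the $Z$-gerbe $\sigma^*\tilde\Pi$.

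By (X4), applied to the factors of $\Omega_0$, such trivializations exist. They therefore form a groupoid equivalent to that of $Z$-torsors on $X-x$. By (X4) again, the pushout of a trivialization along $\lambda$ is an $n$-th root of $O(\pm j)$ on $X-x$, where $\inv\sigma^*\alpha=j/n$. Comparing degrees shows that its monodromy is $\pm j$ modulo $n$. Thus all the trivializations have the same weight $\ee(\pm\sigma^*\alpha)/|Z|$, with a universal sign. Using Proposition~\ref{prop:two_points}, we find the following twisted form of \eqref{eqn:sum}:
\[
\sum_{\chi\in\Irr_\alpha(G)^\Gamma}\Theta(\chi)=\kappa(Z)\mass(\Pi,\pm\alpha).
\]
Here $\kappa(Z)>0$ is the value of $\Theta$ at the trivial character of the neutral gerbe with band $Z$. Define $z(\chi)$ to be $\Theta(\chi)/\kappa(Z)$ or its complex conjugate, according to the sign. Then (i) holds. Proposition~\ref{prop:powers} applies to both the numerator and the denominator, which gives (ii).
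\end{proof}

\subsection{Solvable bands}\label{section:solvable}

Let $|\cdot|_k$ be the absolute value with $|p|_k=p^{-[k:\mathbb{Q}_p]}$. For a twisted gerbe, put
\[
\chs(\Pi,\alpha)=\sum_{\chi\in\Irr_\alpha(G)^\Gamma}\ee(\beta_\chi)\,t_\chi,\qquad t_\chi=\Bigl|\frac{\chi(1)}{|G|}\Bigr|_k.
\]
Each $t_\chi$ is a non-negative power of $p^{[k:\mathbb{Q}_p]}$. The next step extends the count of \cite{YAMAGISHI} for $p$-groups.

\begin{prop}\label{prop:solvable}
If $G$ is solvable, then $\mass(\Pi,\alpha)=\chs(\Pi,\alpha)$.
\end{prop}

Write $\delta=\mass-\chs$. Let $H\subseteq G$ be normal in $\Pi$. For $\theta\in\Irr_\alpha(H)$ with stabilizer $\Pi_\theta$, there is a cocycle $\alpha_\theta$ on $\Pi_\theta/H$ such that $\theta$ extends to an $(\alpha-\alpha_\theta)$-representation of $\Pi_\theta$. For a section $\sigma$ of $\Pi/H$, let $\Pi_\sigma\subseteq\Pi$ be the preimage of $\sigma(\Gamma)$. This is a gerbe with band $H$.

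\begin{lemma}\label{lemma:fubini}
If $\delta(\Pi_\sigma,\alpha)=0$ for all $\sigma$, then $\delta(\Pi,\alpha)=\sum_\theta t_\theta\,\delta(\Pi_\theta/H,\alpha_\theta)$. Here $\theta$ runs over representatives of the $\Pi$-stable $G$-orbits in $\Irr_\alpha(H)$.
\end{lemma}

\begin{proof}
If we sort the sections of $\Pi$ by their image in $\Pi/H$, we get
\[
\mass(\Pi,\alpha)=\frac{1}{|G/H|}\sum_\sigma\mass(\Pi_\sigma,\alpha)=\frac{1}{|G/H|}\sum_\sigma\ \sum_{\theta\text{ fixed by }\sigma}t_\theta\,\ee(\sigma^*\alpha_\theta).
\]
Exchanging the sums gives $\sum_\theta t_\theta\mass(\Pi_\theta/H,\alpha_\theta)$. By Clifford theory, the invariant elements $\chi$ of $\Irr_\alpha(G)$ are uniquely induced from $\theta\otimes\psi$, where $\theta$ is one of our representatives and $\psi$ is an invariant irreducible $\alpha_\theta$-representation of $G_\theta/H$. We have $t_\chi=t_\theta t_\psi$. Inducing the tensor product of the extensions of $\theta$ and $\psi$ shows that $\beta_\chi=\beta_\psi$. So $\chs$ satisfies the same formula.
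\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:solvable}]
First let $G$ be abelian and $\alpha=0$, and let $c\in H^2(k,G)$ be the class of $\Pi$. The invariant characters form the group $H^0(k,G^D)$, and $\beta_\chi=\chi_*c$. By Tate duality, both sides vanish if $c\neq0$. If $c=0$, they are $|H^1(k,G)|/|H^0(k,G)|$ and $|H^2(k,G)|\cdot|\#G|_k^{-1}$. These agree by the Euler characteristic formula.

Next let $G$ be abelian and assume that the commutator pairing of $\alpha$ on $G$ is trivial. Represent $\alpha$ by a cocycle with values in $\mu_n$. For $\beta\in H^2(k,\mu_n)$, the extension of $\Pi$ with class $\alpha+\beta$ has abelian band. The first case and Lemma~\ref{lemma:fubini} for its subgroup $\mu_n$ give $\sum_{j\in\mathbb{Z}/n}\ee(j\beta)\delta(\Pi,j\alpha)=0$ for all $\beta$. Hence $\delta(\Pi,\alpha)=0$.

We now use induction on $|G|$, for all $k$ simultaneously. By Lemma~\ref{lemma:fubini}, the claim holds whenever $\Pi$ normalizes a proper non-trivial subgroup of $G$. It remains to treat an irreducible $\mathbb{F}_m[\Gamma]$-module $G$, with $m$ prime, on which the commutator pairing is non-degenerate. Then $\Irr_\alpha(G)$ has a single element $\chi$, and $\chi(1)^2=|G|$. Put $\rho=\mass/\chs$. By Theorem~\ref{thm:decomposition}, an extension of $k$ of degree $n$ replaces $\rho$ by $\rho^n$.

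Over some extension of degree prime to $m$, the Galois group acts on $G$ through an $m$-group. There $G$ is reducible. So $\rho$ is a root of unity of order prime to $m$. The groups $H^0(k,G)$ and $H^2(k,G)$ vanish, so sections exist, and their classes $\sigma_x$ are indexed by $V=H^1(k,G)$. The Euler characteristic formula gives
\[
\rho=|V|^{-1/2}\sum_{x\in V}\zeta_x,\qquad\zeta_x=\ee(\sigma_x^*\alpha-\beta_\chi),
\]
where $|V|^{1/2}=t_\chi$ is an integer. There is a $(\sigma_x^*\alpha-\beta_\chi)$-representation of $\Gamma$ of dimension $\chi(1)$, so $\zeta_x$ has $m$-power order. Thus $\rho$ lies in an $m$-power cyclotomic field. It follows that $\rho=1$ if $m=2$, and that $\rho=\pm1$ if $m$ is odd.

Let $m$ be odd. After an extension of odd degree we can assume that $\Gamma$ acts on $G$ through a $2$-group, and that $G$ is still irreducible. It suffices to show that $\rho$ is one of the $\zeta_x$. If $m\neq p$, then $V=0$ and this is clear. Let $m=p$. By a theorem of Zarhin, $x\mapsto\zeta_x/\zeta_0$ is a quadratic function whose associated bilinear form is, up to sign, the cup product for the commutator pairing (see \cite[\S2]{PR}). Suppose that $V$ has a subspace $W$ with $W^\perp=W$. Then $\zeta$ is constant on exactly one coset of $W$, and its sum over any other coset is zero. So it suffices to find such a $W$.

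Let $L$ be the splitting field of $G$. It contains $\mu_p$, and its degree over $k$ is prime to $p$. So $V$ is the space of Galois invariants in $G(-1)\otimes L^\times/L^{\times p}$, and it is enough to find a Galois stable subspace of $L^\times/L^{\times p}$ which is its own orthogonal for the Hilbert symbol. Let $U^i$ be the image of the $i$-th unit group, and let $e'=pe/(p-1)$, where $e$ is the absolute ramification index of $L$. We have $(U^i)^\perp=U^{e'+1-i}$ for $1\leq i\leq e'$, and $U^i=U^{i+1}$ if $0<i<e'$ is divisible by $p$ (see \cite{DALAWAT}). If $e'$ is even, then $p$ divides $e'/2$. So in either case $U^{\lfloor e'/2\rfloor+1}$ is the desired subspace.
\end{proof}

\subsection{Arbitrary finite bands}\label{section:finite}

We can now prove the main theorem for finite bands, in a quantitative form.

\begin{thm}\label{thm:finite}
Let $(\Pi,\alpha)$ be Brauer trivial. Then every $z(\chi)$ is a non-negative power of $p^{[k:\mathbb{Q}_p]}$. In particular, $\mass(\Pi,\alpha)$ is an integer which is at least $|\Irr_\alpha(G)^\Gamma|$.
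\end{thm}

Call a finite Galois extension $L$ of $k$ \emph{large} if $\Pi$ is pulled back from an extension $E$ of $Q=\Gal(L/k)$ by $G$, the cocycle $\alpha$ comes from a cocycle on $E$ with values in $L^\times$, and $L$ splits the twisted group algebras of all subgroups of $G$. Large extensions exist.

For a finite $E$-set $S$, let $\Irr_\alpha(S)$ be the set of simple $\alpha$-twisted $G$-equivariant $\kb$-vector bundles on $S$. The group $\Gamma$ acts on it through $Q$. As in \S\ref{section:gerbes}, an invariant element $V$ has a class $\beta_V\in\Br(k)$, and this class is split by $L$. If $H\subseteq E$ surjects onto $Q$, then $\Irr_\alpha(E/H)=\Irr_\alpha(H\cap G)$, compatibly with these classes. For other $H$, the set $\Irr_\alpha(E/H)$ has no invariant elements.

\begin{lemma}\label{lemma:mackey}
Assume that $Q$ is an $\ell$-group for a prime $\ell$. Let $S$ and $S'$ be finite $E$-sets with $|S^H|=|S'^H|$ for all solvable $H\subseteq E$. Then for each $\beta\in\Br(k)$, the sets $\Irr_\alpha(S)$ and $\Irr_\alpha(S')$ have the same number of invariant elements of class $\beta$.
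\end{lemma}

\begin{proof}
Pullback and pushforward make $S\mapsto\mathbb{Z}[\Irr_\alpha(S)]$ a Mackey functor for $E$. For a map $f$ of $E$-sets, the matrix entries of both operations are the numbers $\dim\Hom_G(f^*V',V)$, and they are $Q$-invariant. If $V$ and $V'$ are invariant, this $\Hom$ space is a $(\beta_{V'}-\beta_V)$-representation of $\Gamma$. The classes have $\ell$-power order, so its dimension is divisible by $\ell$ unless $\beta_V=\beta_{V'}$. The non-trivial $Q$-orbits also have cardinality divisible by $\ell$. Modulo $\ell$, the submatrices indexed by the invariant elements of class $\beta$ are therefore compatible with composition. They define a Mackey functor $W$ over $\mathbb{F}_\ell$, and we need to show that $\dim W(S)=\dim W(S')$.

By \cite{DRESS}, the integral Burnside ring of $E$ contains an element $\varepsilon$ which has one fixed point under each solvable subgroup and none under the others. The Burnside ring acts on $\mathbb{Z}[\Irr_\alpha(S)]$ by tensoring with permutation representations of $G$. The permutation character of $\varepsilon$ is trivial, so $\varepsilon$ acts as the identity on $W$.

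By \cite{TW}, the simple Mackey functors are indexed by pairs $(H,M)$, where $H\subseteq E$ and $M$ is a simple module for $\bar N=N_E(H)/H$. The value of such a functor at $S$ is the image of the norm map of $\bar N$ on $\Hom(\mathbb{F}_\ell[S^H],M)$. The Burnside ring acts on its value $M$ at $E/H$ through the number of $H$-fixed points. So $H$ is solvable for every composition factor of $W$.

For solvable $H$, the sets $S^H$ and $S'^H$ have the same number of fixed points under every solvable subgroup of $\bar N$. Conlon's theorem \cite{CONLON} says that a permutation module over $\mathbb{F}_\ell$ is determined by the numbers of fixed points of those subgroups which have a normal $\ell$-subgroup with cyclic quotient. Hence $\mathbb{F}_\ell[S^H]\cong\mathbb{F}_\ell[S'^H]$, and every composition factor of $W$ has the same dimension at $S$ and at $S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
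Let $L$ be large, put $d=[L:k]$, and let $\ell$ be a prime. Let $Q_1\subseteq Q$ be a Sylow $\ell$-subgroup, with preimage $E_1\subseteq E$ and fixed field $k_1$. Put $\Omega=\Spec k_1$ and $\ca{I}=\Irr_\alpha(G)^{Q_1}$. We will show that $z(\chi^\Omega)$ is a non-negative power of $p^{[k_1:\mathbb{Q}_p]}$ for every $\chi\in\ca{I}$. For $\Gamma$-invariant $\chi$, this number is $z(\chi)^{[k_1:k]}$. The degrees $[k_1:k]$ for varying $\ell$ have no common factor, so the theorem will follow.

The table of fixed point numbers of the transitive $E_1$-sets is triangular. So there are rational numbers $r_H$, indexed by the solvable subgroups $H\subseteq E_1$, such that
\begin{equation}\label{eqn:marks}
\sum\nolimits_Hr_H\,|(E_1/H)^{H'}|=1\qquad\text{for all solvable }H'\subseteq E_1.
\end{equation}
If $H$ surjects onto $Q_1$, it defines a gerbe over $k_1$ with solvable band $H\cap G$, and we write $\ca{I}_H=\Irr_\alpha(H\cap G)^{Q_1}$. Otherwise put $\ca{I}_H=\emptyset$. For each non-negative power $t$ of $p^{[k_1:\mathbb{Q}_p]}$, let
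\[
c_t=\sum_Hr_H\sum_{\psi\in\ca{I}_H,\ t_\psi=t}\ee(\beta_\psi),
\]
where $t_\psi$ and $\beta_\psi$ are formed over $k_1$. After clearing denominators and separating signs in \eqref{eqn:marks}, we can apply Lemma~\ref{lemma:mackey} over $k_1$. Together with Brauer triviality, it gives
\begin{equation}\label{eqn:total}
\sum\nolimits_tc_t=\sum\nolimits_{\chi\in\ca{I}}\ee(\beta_\chi)=|\ca{I}|.
\end{equation}

Let $n=1+jd$ with $j\geq0$. Let $k'$ be the compositum of $k_1$ and the unramified extension of $k$ of degree $n$. It has degree $n$ over $k_1$, and its absolute Galois group $\Gamma'$ still has image $Q_1$ in $Q$. We compute $\mass(\Pi_{k'},\alpha)$ in two ways.

The sections of $\Pi_{k'}$ are the lifts $\sigma\colon\Gamma'\to E_1$ of $\Gamma'\to Q_1$. Their images are solvable, so we can insert \eqref{eqn:marks} with $H'=\sigma(\Gamma')$ in the definition of the mass. The sum
\[
\frac{1}{|G|}\sum\nolimits_\sigma|(E_1/H)^{\sigma(\Gamma')}|\,\ee(\sigma^*\alpha)
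\]
is the mass over $k'$ of the gerbe defined by $H$, or zero if $H$ does not surject onto $Q_1$. Proposition~\ref{prop:solvable} evaluates it. Since $n\beta_\psi=\beta_\psi$, we get $\mass(\Pi_{k'},\alpha)=\sum_tc_tt^n$. On the other hand, Theorem~\ref{thm:decomposition}, applied to $\Pi^\Omega$ and the unramified extension of degree $n$, gives $\mass(\Pi_{k'},\alpha)=\sum_{\chi\in\ca{I}}z(\chi^\Omega)^n$. Thus
\[
\sum\nolimits_tc_t\,t^{1+jd}=\sum\nolimits_{\chi\in\ca{I}}z(\chi^\Omega)^{1+jd}\qquad\text{for all }j\geq0.
\]

Distinct exponential functions of $j$ are linearly independent. So $c_t$ is the sum of the roots of unity $z(\chi^\Omega)/t$ over those $\chi\in\ca{I}$ with $z(\chi^\Omega)^d=t^d$. Each $\chi$ occurs for at most one $t$. By \eqref{eqn:total}, we have written $|\ca{I}|$ as a sum of at most $|\ca{I}|$ roots of unity. Hence every $\chi\in\ca{I}$ occurs, and all these roots of unity are equal to one. In other words, each $z(\chi^\Omega)$ is one of the numbers $t$.
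\end{proof}

\begin{rmk}
The proof does not identify the exponent belonging to an individual $\chi$. One expects $z(\chi)=\ee(\beta_\chi)t_\chi$ for every twisted gerbe. We do not prove this, and it is not needed below.
\end{rmk}

\section{Neutrality of Tannakian categories}\label{section:neutrality}

\subsection{Arbitrary bands}\label{section:arbitrary}

We now let $k$ be any local field of characteristic zero and prove the theorem stated in the introduction.

\begin{thm}\label{thm:main}
A Tannakian category over $k$ whose simple objects have commutative endomorphism rings is neutral.
\end{thm}

The proof has three steps, which treat finite, algebraic and general bands.

\begin{lemma}\label{lemma:positive}
If a twisted gerbe over $k$ is Brauer trivial, then $\mass(\Pi,\alpha)\geq0$. The inequality is strict if $\alpha=0$.
\end{lemma}

\begin{proof}
For $p$-adic $k$ this is Theorem~\ref{thm:finite}, and for $k=\mathbb{C}$ it is clear. Let $k=\mathbb{R}$, and choose $\tilde\Pi$ with $Z=\mu_n$. The twisted Frobenius--Schur indicator $|\tilde G|^{-1}\sum_{x\in\tilde\Pi-\tilde G}\chi(x^2)$ is $\ee(\beta_\chi)$ if $\chi$ is invariant, and zero otherwise. Multiplying by $\chi(1)$ and summing over the $\chi$ above $\lambda$ gives $\mass(\Pi,\alpha)=\sum\ee(\beta_\chi)\chi(1)/|G|$, where the sum is over $\Irr_\alpha(G)^\Gamma$.
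\end{proof}

\begin{prop}\label{prop:algebraic}
Theorem~\ref{thm:main} holds for finitely generated Tannakian categories.
\end{prop}

\begin{proof}
We need a section of $\Pi\to\Gamma$. The unipotent radical of $G$ acts trivially on simple objects, and sections lift along it because $H^2(k,\mathbb{G}_a)=0$. So we can assume that $G^\circ$ is reductive.

Choose a pinning of $G^\circ$ and let $\Pi_1\subseteq\Pi$ be its stabilizer. Then $\Pi=G^\circ\Pi_1$, and $\Pi_1\cap G^\circ$ is the center of $G^\circ$. Each character $\nu$ of this center is the central character of a unique irreducible representation $V_\nu$ of $G^\circ$ with minuscule highest weight, where we include the one-dimensional representations. Fix highest weight vectors. The pinning gives a semilinear action of $\Pi_1$ on $\bigoplus V_\nu$ which permutes them. For a representation $W$ of $\Pi_1$ with central weight spaces $W_\nu$, the space $\bigoplus V_\nu\otimes W_\nu$ is then a representation of $\Pi$. This identifies the representations of $\Pi_1$ with those representations of $\Pi$ whose highest weights are minuscule. The inverse functor takes highest weight vectors. So $\Pi_1$ satisfies our hypothesis, and we can assume that $G^\circ$ is a torus $S$.

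Let $\Lambda$ be the character lattice of $S$. Put $\bar\Pi=\Pi/S$, a gerbe with finite band $\bar G$, and let $c\in H^2(\bar\Pi,S(\kb))$ be the class of $\Pi$. A section $\sigma$ of $\bar\Pi$ gives $S$ a $k$-structure, and it lifts to $\Pi$ if and only if $\sigma^*c=0$. By Tate--Nakayama duality, this holds if and only if the finite order character $\nu\mapsto\ee(\nu_*\sigma^*c)$ of the fixed lattice $\Lambda^\sigma$ is trivial. Choose a Euclidean norm on $\Lambda$. For $\epsilon>0$ we have
\[
\sum_\sigma\sum_{\nu\in\Lambda^\sigma}\exp(-\epsilon\|\nu\|^2)\,\ee(\nu_*\sigma^*c)=\sum_\nu\exp(-\epsilon\|\nu\|^2)\,|\bar G_\nu|\mass(\bar\Pi_\nu,\nu_*c).
\]
On the right, $\nu$ runs over the characters whose stabilizer $\bar\Pi_\nu$ surjects onto $\Gamma$. Induction identifies the $\nu_*c$-representations of $\bar\Pi_\nu$ with the representations of $\Pi$ whose weights lie in the orbit of $\nu$. So these twisted gerbes are Brauer trivial. By Lemma~\ref{lemma:positive}, the right hand side is at least $|\bar G|\mass(\bar\Pi,0)$, which is positive and independent of $\epsilon$.

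On the left there are finitely many $\sigma$. If $\sigma$ does not lift, then the inner sum tends to zero with $\epsilon$, by Poisson summation. So some $\sigma$ lifts.
\end{proof}

The last step adapts Deligne's argument for the existence of fiber functors over an algebraically closed field (see \cite[\S6.4]{COULEMBIER}).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By a subcategory of $\ca{T}$ we mean a full subcategory closed under sums, tensor products, duals and subquotients. Let $\ca{T}_i$ run over the finitely generated ones. Each has a non-empty set of isomorphism classes of fiber functors over $k$ by Proposition~\ref{prop:algebraic}, and this set is finite. We can therefore choose fiber functors $\omega_i$ whose classes are compatible under restriction. Call a fiber functor $\omega$ on a subcategory $\ca{T}'$ \emph{good} if $\omega|_{\ca{T}_i}\cong\omega_i$ for all $\ca{T}_i\subseteq\ca{T}'$. By Zorn's lemma there is a maximal good pair $(\ca{T}',\omega)$.

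Fix $j$ and put $\ca{T}_0=\ca{T}'\cap\ca{T}_j$. This category is finitely generated, since its band is a quotient of an algebraic group. The gerbe of the subcategory $\ca{T}'\vee\ca{T}_j$ generated by $\ca{T}'$ and $\ca{T}_j$ is the fiber product of their gerbes over that of $\ca{T}_0$. On bands, this is the isomorphism $G/(H\cap H')\cong G/H\times_{G/HH'}G/H'$ for normal subgroups $H$ and $H'$. Every isomorphism $v\colon\omega|_{\ca{T}_0}\to\omega_j|_{\ca{T}_0}$ therefore gives a fiber functor $\omega_v$ on $\ca{T}'\vee\ca{T}_j$ which extends $\omega$. Its class only depends on $v$ modulo $\Aut(\omega_j)$. There are finitely many such classes of $v$, because the kernel of the map between the two automorphism group schemes has finite $H^1$.

For $\ca{T}_0\subseteq\ca{T}_i\subseteq\ca{T}'$, let $U_i$ be the set of classes of $v$ for which $\omega_v$ restricts to the chosen class on $\ca{T}_i\vee\ca{T}_j$. The same description of the gerbe of $\ca{T}_i\vee\ca{T}_j$ shows that $U_i$ is non-empty. The $U_i$ form a filtered decreasing family of subsets of a finite set, so they have a common element $v$. Every finitely generated subcategory of $\ca{T}'\vee\ca{T}_j$ lies in some $\ca{T}_i\vee\ca{T}_j$, so $\omega_v$ is good. By maximality, $\ca{T}_j\subseteq\ca{T}'$. As $j$ was arbitrary, $\ca{T}'=\ca{T}$.
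\end{proof}

\subsection{Applications}\label{section:applications}

The first two applications use that the scalar extension $\ca{T}_{k'}$ of a Tannakian category is Tannakian \cite{SCHAEPPI}. In characteristic zero, its simple objects are the summands of the semisimple objects $V_{k'}$ with $V\in\ca{T}$ simple, and $\End(V_{k'})=\End(V)\otimes_kk'$.

Over a $p$-adic field, a central simple algebra is split by every extension whose degree is divisible by its index. The same phenomenon occurs for Tannakian categories.

\begin{cor}
Let $\ca{T}$ be a Tannakian category over a $p$-adic field $k$. Let $n$ be a positive integer which is divisible by $[K:k]$ for every maximal subfield $K$ of the endomorphism ring of a simple object. Then $\ca{T}$ has a fiber functor over every finite extension $k'$ of $k$ whose degree is divisible by $n$.
\end{cor}

\begin{proof}
Let $\End(V)$ have center $K_0$ and index $r$. Then $r[K_0:k]$ divides $[k':k]$. So every factor of $K_0\otimes_kk'$ has degree divisible by $r$ over $K_0$, and it splits $\End(V)$. Hence Theorem~\ref{thm:main} applies to $\ca{T}_{k'}$.
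\end{proof}

The next corollary applies in particular to Tannakian categories of numerical motives. It is a counterpart to the example of supersingular elliptic curves.

\begin{cor}
Let $\ca{T}$ be a Tannakian category over a number field $K$, and let $v$ be a place of $K$. Assume that the endomorphism ring of every simple object is split at all places of its center above $v$. Then $\ca{T}$ has a fiber functor over $K_v$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\ca{T}_{K_v}$.
\end{proof}

For abelian kernels, the following is the theorem of Demu\v{s}kin and \v{S}afarevi\v{c} \cite{DS}.

\begin{cor}
Let $L/k$ be a finite Galois extension of local fields of characteristic zero, and let $E\to\Gal(L/k)$ be a surjection of finite groups. If the crossed product $L\rtimes E$ is a product of matrix algebras over fields, then $\Gamma\to\Gal(L/k)$ lifts to a continuous homomorphism $\Gamma\to E$.
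\end{cor}

\begin{proof}
The finite dimensional modules over $L\rtimes E$ form the Tannakian category of the gerbe $E\times_{\Gal(L/k)}\Gamma$. Its sections are the required lifts.
\end{proof}

\begin{cor}
Let $H$ be a linear algebraic group over a local field $k$ of characteristic zero with $H^1(k,H)=1$, for example $H=\mathrm{SL}_n$. Let $W$ be a homogeneous space of $H$, with arbitrary geometric stabilizers. If every simple $H$-equivariant vector bundle on $W$ has a commutative endomorphism ring, then $W(k)\neq\emptyset$.
\end{cor}

\begin{proof}
The stack $[W/H]$ is an affine gerbe, and its Tannakian category is that of equivariant vector bundles on $W$. By Theorem~\ref{thm:main} it has a $k$-point, that is, an $H$-torsor over $k$ with an equivariant map to $W$. This torsor is trivial.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Theorem~\ref{thm:main} fails over number fields. Over $K=\mathbb{Q}(\sqrt7)$, the number $16$ is an eighth power everywhere locally but not globally. By Poitou--Tate duality there is a non-zero class $c\in H^2(K,\mathbb{Z}/8)$ which vanishes at all places. The corresponding gerbe is not neutral. Its classes $\beta_\chi=\chi_*c$ vanish at all places, so they vanish.

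The hypothesis of Theorem~\ref{thm:main} is necessary for neutrality if the band is commutative, since the $\beta_\chi$ are then images of the class of the gerbe. It is not necessary in general: the quaternion group of order eight has a simple representation over $\mathbb{Q}_2$ with a noncommutative endomorphism ring.
\end{rmk}

\end{document}
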